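\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\TT{\mathbb T}
\newcommand\bA{\mathbb A}
\newcommand\eps{\varepsilon}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\bfe{\mathbf e}
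\newcommand\bfr{\mathbf r}
\newcommand\bfm{\mathbf m}
\newcommand\sT{\mathsf T}
\newcommand\amp{\mathfrak a}
\newcommand\diag{\operatorname{diag}}

\title{Existence of galloping detonation waves\\ in compressible gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the reactive Navier--Stokes equations of an ideal gas with
one-step Arrhenius kinetics possess time-periodic, or galloping, detonation
solutions. Previous existence theorems depend on spectral hypotheses that have
been checked only numerically. We show that, for small viscosity, galloping
waves bifurcate near each value of the heat release at which the number of
unstable inviscid modes changes, whatever the multiplicity or speed of the
crossing. The same holds with activation energy as the parameter, outside a
discrete set of heat releases, and there are infinitely many such transitions if
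the burnt gas is hotter than the shocked gas. The only spectral condition is
that the nonreacting leading shock have no nonzero imaginary eigenvalue. This
holds for strong shocks in common gases, and for adiabatic index near one, so
that in these cases the result is unconditional.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we construct galloping detonation waves for the Navier--Stokes
equations of a reacting ideal gas. Zumbrun's conditional stability theorem
\cite{Z1} is one of a series of results \cite{TZ1,TZ2,SS,Z1} on the dynamics near
a linearly unstable viscous shock or detonation. The phenomenon behind this
series is the pulsation of detonation fronts, which is familiar from experiment
and computation \cite{FW,LS,BMR}. All of these results take the instability as a
hypothesis. In particular, Texier and Zumbrun \cite{TZ2} obtain galloping
detonations provided that a simple pair of eigenvalues crosses the imaginary
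axis transversally, with no other nonzero eigenvalue on the axis. To our
knowledge this has not been proved for any detonation, and the existence of
galloping solutions has remained open.

The obstacle is that a crossing occurs at parameter values where nothing is
explicit, so that there is no evident way to check simplicity, transversality
or nonresonance. We replace all three by a count of unstable eigenvalues. We
show that crossings are isolated, transfer the count from the inviscid to the
viscous problem uniformly in the parameter, and solve the nonlinear problem by a
topological argument.

In Lagrangian coordinates, in a frame attached to a front whose speed has been
scaled to $-1$, the equations are
\begin{equation}\label{rns}
\begin{aligned}
v_t+v_x-u_x&=0,\\
u_t+u_x+p_x&=\eps(\nu u_x/v)_x,\\
E_t+E_x+(pu)_x&=\eps\big((\nu uu_x+\kappa e_x)/v\big)_x+q\varphi(T)z,\\
z_t+z_x&=\eps(d_0z_x/v^2)_x-\varphi(T)z.
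\end{aligned}
\end{equation}
Here $v$ is specific volume, $u$ velocity, $E=e+u^2/2$ energy, $z$ the mass
fraction of reactant and $q$ the heat release. The temperature is
$T=pv=\Gamma e$, where $\Gamma=\gamma-1>0$, and the sound speed is
$c=\sqrt{\gamma p/v}$. The constants $\nu,\kappa,d_0>0$ are fixed. With
$U=(v,u,E)$, $W=(U,z)$ and $\bfe_R=(0,0,q,-1)^T$, we write \eqref{rns} as
\[
W_t+F(W)_x=\eps(B(W)W_x)_x+R(W),\qquad R(W)=\varphi(T)z\,\bfe_R .
\]

Fresh gas arrives from $x=-\infty$ in a state $W_-$ with $z_-=1$ and Mach number
$M=1/c_->1$. By Galilean invariance we take $u_-=v_-$, and we put $P=p_-+v_-$.
Steady inviscid flows then satisfy
\begin{equation}\label{rayleigh}
u=v,\quad p=P-v,\quad Q(v)+qz=Q(v_-)+q,\qquad
Q(v):=\frac{\gamma}{\Gamma}v(P-v)+\frac{v^2}2 .
\end{equation}
The function $Q$ is concave, with $Q'=v(c^2-1)/\Gamma$ and maximum at
$v_{CJ}=\gamma P/(\gamma+1)<v_-$. We consider overdriven waves throughout:

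\medskip
(H1)\quad $0\le q<q_{CJ}:=Q(v_{CJ})-Q(v_-)$.
\medskip

\noindent
For each $z\in[0,1]$, \eqref{rayleigh} has one solution with $v<v_{CJ}$. It has
$c>1$, and we denote its temperature by $\sT(z)$. For $z=1$ it is the Neumann
state $W_*$, with $v_*=2v_{CJ}-v_-$, and for $z=0$ it is the burnt state $W_+$.
The reaction rate is of Arrhenius type with activation energy $\cE\ge0$,
\[
\varphi(T)=k_0\chi(T)e^{-\cE/T},\qquad k_0>0.
\]
As usual, $\chi\ge0$ is a smooth ignition cutoff, equal to $0$ for $T\le T_1$ and
to $1$ for $T\ge T_2$, where $T_-<T_1<T_2<\min\{T_*,v_{CJ}(P-v_{CJ})\}$. Thus
$\chi(\sT(z))=1$.

The Zeldovich--von Neumann--D\"oring (ZND) wave $W^0$ equals $W_-$ for $x<0$.
For $x>0$ it runs through the states just described, with
\[
(z^0)'=-r(z^0),\qquad z^0(0)=1,\qquad r(z):=z\varphi(\sT(z)).
\]
Its unstable modes are the zeros in $\Re\lambda>0$ of Erpenbeck's stability
function $D(\lambda)$, recalled in Section \ref{s:prelim}. Let $N(q,\cE)$ be their
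number, counted with multiplicity. It does not depend on $k_0$, which only sets
the unit of length and time. For small $\eps>0$, \eqref{rns} has a steady
solution $\bar W^\eps$ close to $W^0$ (Lemma \ref{profile}). In it the jump from
$W_-$ to $W_*$ is replaced by $\hat W(x/\eps)$, where $\hat W$ is the shock layer
of the nonreacting Navier--Stokes equations. On this layer we impose the first
of the genericity conditions of \cite{Z1}:

\medskip
(D1)\quad The nonreacting equations linearized about $\hat W$ have no eigenvalue
in $i\R\setminus\{0\}$.
\medskip

\noindent
This condition does not involve $q$ or $\cE$. Its role is to exclude resonance
with harmonics of frequency $O(1/\eps)$.

We vary $(q,\cE)\in\cP:=[0,q_{CJ})\times[0,\infty)$ along a coordinate line, and
call the varying coordinate $\mu$. As in \cite{Z1}, a perturbation $V=(v,V_2)$,
with $V_2\in\R^3$, is measured in the mixed norm
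$|V|_{H^{1,2}}^2=|v|_{H^1}^2+|V_2|_{H^2}^2$. Let $\TT=\R/2\pi\mathbb Z$ and
$\cX=H^1(\TT;H^{1,2})$.

\begin{definition}\label{gallop}
A value $\mu_0>0$ is a \emph{galloping point} if there is $\omega_0>0$, with
$D(i\omega_0)=0$ at $\mu_0$, such that the following holds for every $\delta>0$
and all $0<\eps<\eps_0(\delta)$. For every sufficiently small $\amp>0$ there are
$\mu$ and $\omega$ within $\delta$ of $\mu_0$ and $\omega_0$, and $V\in\cX$, such that
\[
W(x,t)=\bar W^\eps_\mu(x)+V(x,\omega t)
\]
solves \eqref{rns} and
$C^{-1}\amp\le|\partial_\tau V|_{L^2(\TT;H^{1,2})}\le|V|_\cX\le C\amp$, with $C$
independent of $\amp$.
\end{definition}

Such a solution joins $W_-$ to $W_+$, is periodic in time, and is not a
traveling wave. The first theorem says that a change of stability produces
galloping.

\begin{theorem}\label{t:transition}
There is a set $\cQ\subset(0,q_{CJ})$, without accumulation point in
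$[0,q_{CJ})$, with the following property. Let $\mu=q$ with $\cE\ge0$ fixed, or let
$\mu=\cE$ with $q\notin\cQ$ fixed. Then $N$ is finite, and is locally constant off a
locally finite set of $\mu$. Under {\rm(D1)}, every $\mu_0$ with
$N(\mu_0+)\ne N(\mu_0-)$ is a galloping point.
\end{theorem}

To show that such changes occur, we ask that the reaction heat the gas:

\medskip
(H2)\quad $T_+>T_*$.
\medskip

\noindent
By \eqref{rayleigh}, this means $q>0$ and $v_*+v_+<P$. It holds for an interval
$0<q<q_0$ if $\gamma(3-\gamma)M^2>3\gamma-1$. It holds for all $0<q<q_{CJ}$ if
$\gamma(2-\gamma)M^2\ge2\gamma-1$, for instance if $\gamma=1.4$ and $M\ge1.47$.

\begin{theorem}\label{t:existence}
Assume {\rm(D1)}, and let $q_1$ satisfy {\rm(H1)--(H2)}.
\begin{enumerate}
\item[\rm(a)] For every sufficiently large $\cE$ there is a galloping point
$q\in(0,q_1)$.
\item[\rm(b)] If $q_1\notin\cQ$, the line $q=q_1$ contains a sequence of galloping
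points $\cE_j\to\infty$.
\end{enumerate}
Condition {\rm(D1)} is satisfied, and such $q_1$ exist, in each of the following
cases:
\begin{enumerate}
\item[\rm(i)] $1<\gamma<3$, $2/3<\kappa/\nu\le9/5$, and $M$ is sufficiently large;
\item[\rm(ii)] $M>1$ and $\nu,\kappa>0$ are arbitrary, and $\gamma$ is sufficiently
close to $1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (i) includes the constants of air, and rests on a recent theorem of
Humpherys \cite{Hu}. Case (ii) is independent of that theorem. Both are treated
in Appendix \ref{examples}.
\end{remark}

\subsection{Discussion and open problems}

The closest earlier results are the conditional Hopf theorem of \cite{TZ2} and
Zumbrun's study of the ZND limit \cite{Z2}. The latter shows that the nonstable
viscous eigenvalues converge either to those of the ZND wave or, after
rescaling, to those of $\hat W$. It infers examples of Hopf bifurcation from
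numerical studies of the ZND spectrum. Proposition \ref{viscous} below is a form
of this convergence theorem. We prove it because we need it uniformly in $\mu$
and on the whole imaginary axis.

Several other ingredients have known sources. The viscous profiles are due to
Gasser and Szmolyan \cite{GS}; see also \cite{Wi}. Stability of ZND waves at high
frequency and for small heat release was proved in \cite{Z3}. The limit
$\cE\to\infty$, which we use to supply transitions, follows the formal
asymptotics of Buckmaster and Neves \cite{BN}; see also \cite{Sh}. Fourier
expansion in time was applied to Hopf bifurcation of strictly parabolic shocks
by Sandstede and Scheel \cite{SS}. The use of a crossing number in place of
simplicity and transversality goes back to \cite{AY,Iz,CMY}. It requires
isolated crossings, which we obtain by continuing $D$ to an entire function and
considering the common zeros of $D(\lambda)$ and $D(-\lambda)$. Finally, the
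absence of smoothing in $v$ is handled by an observation used in \cite{Z1}: the
first equation of \eqref{rns} is linear, and the nonlinearity maps $H^{1,2}$ to
$L^2$.

We do not determine the direction of bifurcation or the stability of the
galloping waves. The range of amplitudes depends on $\eps$, so that we obtain no
periodic solution of the inviscid equations. The Chapman--Jouguet case
$q=q_{CJ}$ is not covered. The threshold $\eps_0$ depends on $j$ in Theorem
\ref{t:existence}(b). The computations of \cite{BHLZ}, in which stability returns
for fixed viscosity and very large $\cE$, suggest that it must.

Below, $C$ and $\theta$ denote large and small positive constants, uniform on
compact subsets of $\cP$, except in Section \ref{s:square}, where they are uniform
as $\cE\to\infty$.

\section{The inviscid spectrum}

\subsection{Preliminary estimates}\label{s:prelim}

For $x>0$ let $A=dF(W^0)=\diag(a,1)$ and $\cC=dR(W^0)$. These are analytic
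functions of $z=z^0(x)\in[0,1]$ and of $(q,\cE)$. The $3\times3$ matrix $a$ has
eigenvalues $1-c$, $1$, $1+c$, with left eigenvectors
\[
\ell_1=dp-c\,du,\qquad \ell_2=de+p\,dv,\qquad \ell_3=dp+c\,du .
\]
Put $U^\sharp=U+qz\bfe_3$. Let $W$ and $\tilde W$ both satisfy \eqref{rayleigh}, and
let $\delta$ denote their difference. Then $\delta u=\delta v$ and
$\delta(E+qz)-u\,\delta u=-\tilde p\,\delta v$. Hence, with $\ell_j$ evaluated at $U$,
\begin{equation}\label{jumps}
\ell_{1,3}\,\delta U^\sharp=-\Big(\frac{p+\Gamma\tilde p}{v}\pm c\Big)\delta v,
\qquad \ell_2\,\delta U^\sharp=-(\delta v)^2,
\end{equation}
where the upper sign belongs to $\ell_1$.

Write $[W]=W_*-W_-$. In a normal mode with shock displacement $e^{\lambda t}$, the
flux perturbation $g$ vanishes for $x<0$, where the flow is supersonic. For $x>0$
it satisfies
\[
g'=Gg,\qquad G:=(\cC-\lambda)A^{-1},\qquad g(0)=\lambda[W]-R(W_*).
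\]
The limit $G_+=G(+\infty)$ has the eigenvalues
\[
\lambda\sigma,\quad-\lambda,\quad-\frac{\lambda}{1+c_+},\quad-\lambda-\varphi_+,
\qquad\text{where }\sigma:=\frac1{c_+-1}>0,\quad\varphi_+:=\varphi(T_+).
\]
With $\ell=\ell_1(U_+)$, a left eigenvector for $\lambda\sigma$ is
$Z_+=\big(\ell,\ \varphi_+q\,\ell\bfe_3/(\varphi_++\lambda(1+\sigma))\big)$.
Define a solution $Z=e^{-\lambda\sigma x}Z^\flat$ of $Z'=-ZG$ by
\begin{equation}\label{volterra}
Z^\flat(x)=Z_++\int_x^\infty Z^\flat(x')\,(G(x')-G_+)\,
e^{(G_+-\lambda\sigma)(x'-x)}\,dx'.
\end{equation}
Near any compact subset of $\Re\lambda\ge0$ we have $|G-G_+|\le Ce^{-\theta x}$ and
$|e^{(G_+-\lambda\sigma)x}|\le Ce^{\theta x/2}$. So iteration gives a unique bounded
solution, analytic in $\lambda$ and continuous in $(q,\cE)$. For $\Re\lambda>0$, $Z$
spans the decaying solutions of the adjoint equation, and $g$ decays if and only
if
\[
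D(\lambda):=Z(0)\big(\lambda[W]-R(W_*)\big)
\]
vanishes. This is the stability function of \cite{Er}.

Let $y=(Z_1,Z_2,Z_3)$ and $w=-ZR(W^0)$. Using $A(W^0)'=R(W^0)$ and
$\varphi'=\cE\varphi/T^2$, we find
\begin{equation}\label{yw}
y'=\lambda ya^{-1}+\cE wb,\qquad w'=\lambda w-\lambda y(U^\sharp)',\qquad
D=\lambda y(0)[U]+w(0).
\end{equation}
Here $b=T^{-2}dT\,a^{-1}$, and $(U^\sharp)'=-r\bfm$ with $\bfm=q(I-a^{-1})\bfe_3$. As
functions of $z$, the coefficients $a,b,\bfm$ do not depend on $\cE$ or $k_0$.

We state the high-frequency estimate in a form that will also cover the viscous
problem.

\begin{lemma}\label{tracking}
Fix $\theta>0$ with $z^0\le Ce^{-\theta x}$. Let $\Re\lambda\ge0$ and
\[
\tilde G=-\lambda\cM(z^0(x))+G_1(z^0(x))+\Theta(x),\qquad
|\lambda|^{-1}+\int_0^\infty e^{\theta x/2}|\Theta|\,dx\le\delta,
\]
where $\cM$ and $G_1$ are within $\delta$ of $A^{-1}$ and $\cC A^{-1}$ in $C^2[0,1]$.
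Suppose that $\cM$ has the block-diagonal form of $A$, and that its eigenvalue
$m_1$ near $1/(1-c)$ and its other eigenvalues $m_j$ satisfy
$\Re(\lambda m_1)\le0\le\Re(\lambda m_j)$. Let $\rho_+$ be the eigenvalue of
$-\lambda\cM(0)+G_1(0)$ nearest to $-\lambda m_1(0)$. If $\delta$ is small, then
$Z'=-Z\tilde G$ has a solution such that $e^{\rho_+x}Z$ has a nonzero limit at
$+\infty$ and $Z(0)=(\ell_1(U_*),0)+O(\delta)$.
\end{lemma}

\begin{proof}
Each block of $\cM$ has simple eigenvalues, so a block-diagonal matrix $S(z)$
diagonalizes $\cM$. The equation for $ZS$ has coefficient
$-\lambda\diag(m_j)+G_2(z^0)+O(|\Theta|)$, where $G_2=S^{-1}G_1S+rS^{-1}S_z$ is
bounded in $C^1$. We have $r(0)=0$ and $\cC A^{-1}=\varphi_+\bfe_R\bfe_4^T$ at $z=0$.
So, up to $O(\delta)$, only the last column of $G_2(0)$ is nonzero, and its last
entry is $-\varphi_+$. Scaling the last column of $S$ by a fixed constant, we make
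the other three entries smaller than $\theta/10$.

Since $m_1$ is separated from the other $m_j$, a further change of basis, of the
form $I+O(|\lambda|^{-1})$ in $C^1[0,1]$, brings $-\lambda\diag(m_j)+G_2$ to block
form $\diag(\rho,G_3)$ with $\rho$ scalar. It changes the diagonal blocks by
$O(|\lambda|^{-1})$. Therefore the Hermitian part of $G_3-\rho$ is at most
$\theta/2+Cz^0$, and the propagator of $\diag(0,G_3-\rho)$ satisfies
$|\Psi(x',x)|\le Ce^{\theta(x'-x)/2}$ for $x'\ge x$. The remaining terms are
$\Theta_1=O(|\Theta|+z^0/|\lambda|)$. The equation
\[
Z^\flat(x)=\bfe_1^T+\int_x^\infty Z^\flat(x')\Theta_1(x')\Psi(x',x)\,dx'
\]
is thus a contraction in $L^\infty$. Its solution is $\bfe_1^T+O(\delta)$ and tends
to $\bfe_1^T$. Multiply it by $\exp(-\int_0^x\rho)$ and undo the changes of basis.
\end{proof}

\begin{corollary}\label{basic}
The zeros of $D$ in $\Re\lambda\ge0$ are bounded, locally uniformly on $\cP$. The
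origin is a simple zero. For $q=0$ there is no other zero in $\Re\lambda\ge0$.
\end{corollary}

\begin{proof}
For large $|\lambda|$ with $\Re\lambda>0$, Lemma \ref{tracking} shows that $Z(0)$ is a
nonzero multiple of $(\ell_1(U_*),0)+O(|\lambda|^{-1})$. This extends to
$\Re\lambda=0$ by continuity. As $\ell_1(U_*)[U]\ne0$ by \eqref{jumps}, we get $D\ne0$.

At $\lambda=0$ we have $y=\ell$ and $w=0$. Differentiating \eqref{yw} in $\lambda$
gives $D'(0)=\ell(U_+^\sharp-U_-^\sharp)$, which is nonzero by \eqref{jumps}. For $q=0$
we have $Z=(e^{-\lambda\sigma x}\ell,0)$ and $D=\lambda\ell[U]$.
\end{proof}

\subsection{Isolation of crossings}

\begin{proposition}\label{isolation}
There is a locally finite subset $\cQ\not\ni0$ of $[0,q_{CJ})$ such that, on each
line $\cE=\mathrm{const}$ and each line $q=\mathrm{const}\notin\cQ$, the set of
parameters for which $D$ has a zero in $i\R\setminus\{0\}$ is locally finite.
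\end{proposition}

\begin{proof}
{\it (i) (Continuation to an entire function)}
As a function of $z$, $Z$ satisfies $zZ_z=ZG/\varphi$. Expand
$G/\varphi=\sum_{j\ge0}G^{(j)}z^j$. The Frobenius solution
$z^\varrho\sum_{n\ge0}Z^{(n)}z^n$, with $\varrho=\lambda\sigma/\varphi_+$ and
$Z^{(0)}=Z_+$, is determined by
\[
Z^{(n)}(\varrho+n-G^{(0)})=\sum_{j=1}^nZ^{(n-j)}G^{(j)} .
\]
The matrix on the left has determinant
$n(n+\varrho_2)(n+1+\varrho_2)(n+\varrho_3)$, where
$\varrho_2=\lambda(\sigma+1)/\varphi_+$ and
$\varrho_3=\lambda(\sigma+(1+c_+)^{-1})/\varphi_+$. The vector $Z_+$ has denominator
$1+\varrho_2$. Divide the series by
$\boldsymbol\Gamma(1+\varrho_2)^2\boldsymbol\Gamma(1+\varrho_3)$, where
$\boldsymbol\Gamma$ is Euler's function. Then every coefficient is holomorphic in
$(\lambda,q,\cE)$ near $\C\times\cP$. Locally in these variables,
$(\varrho+n-G^{(0)})^{-1}=O(1/n)$ for large $n$, so the series converges uniformly
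for small $z$.

Continue the solution to $z=1$, apply it to $\lambda[W]-R(W_*)$, and divide by
$\lambda$. This gives a function $\tilde D$, holomorphic near $\C\times\cP$. Since
$e^{\varphi_+x}z^0(x)$ has a positive limit, $\tilde D$ equals $D/\lambda$ times a
nonvanishing factor on $\Re\lambda\ge0$.

{\it (ii) (Pairs of opposite zeros)}
Let $\Sigma\subset\cP$ be the set of parameters for which
$\tilde D(\lambda)=\tilde D(-\lambda)=0$ for some $\lambda\in\C$. Because
$D(\bar\lambda)=\overline{D(\lambda)}$, it contains every parameter for which $D$ has
a zero in $i\R\setminus\{0\}$. One of $\pm\lambda$ lies in $\Re\lambda\ge0$. So, by
Corollary \ref{basic}, such $\lambda$ are locally uniformly bounded, and $\Sigma$ does
not meet $\{q=0\}$.

Near a given parameter, choose a disk about $0$ that contains all such $\lambda$
and has no zero of $\tilde D$ on its boundary. The monic polynomial $\wp(\lambda)$
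whose roots are the zeros of $\tilde D$ in this disk has coefficients analytic in
$(q,\cE)$. Locally, $\Sigma$ is the zero set of the resultant of $\wp(\lambda)$ and
$\wp(-\lambda)$. Hence a coordinate line either lies in $\Sigma$ or meets it in a
locally finite set. Each line $\cE=\mathrm{const}$ is of the second kind, as it
contains a point with $q=0$. Let $\cQ=\{q:(q,0)\in\Sigma\}$. Then each line
$q=\mathrm{const}\notin\cQ$ is also of the second kind.
\end{proof}

\subsection{Existence of crossings}\label{s:square}

In this subsection $q$ is fixed, (H2) holds, and $\cE\to\infty$. Since $v(P-v)$ is
concave and $v$ decreases with $z$, we have $\sT(z)>T_*$ for $z<1$, $v_*<P/2$, and
\[
\beta:=-\sT'(1)/T_*^2=q\,b_*\bfe_3>0 .
\]
Fix $z_1\in(0,1)$ with $\sT'<0$ on $[z_1,1]$, and choose $k_0$ so that $z^0(1)=z_1$.

\begin{lemma}\label{square}
For every $z_2<1$, $\cE\int_{\{z^0\le z_2\}}z^0\,dx\to0$. In particular
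$z^0(x)\to1$ for $x<1$. Moreover, $\cE(1-x)r(z^0(x))$ is bounded on $[0,1]$ and
tends to $1/\beta$ for $x<1$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $\sT\ge T_*+2\delta$ on $[0,z_2]$. Since $\sT\le T_*+\delta$ near
$z=1$,
\[
1=\int_{z_1}^1\frac{dz}{r}\ge\frac{e^{\cE/(T_*+\delta)}}{Ck_0},\qquad
\int_{\{z^0\le z_2\}}z^0\,dx=\int_0^{z_2}\frac{dz}{\varphi}
\le\frac{e^{\cE/(T_*+2\delta)}}{k_0}.
\]
So the last integral is exponentially small. Next, with $z=z^0(x)$,
\[
\cE(1-x)r(z)=\cE\int_{z_1}^z\frac{z}{z'}
\exp\Big(-\frac{\cE}{\sT(z)}+\frac{\cE}{\sT(z')}\Big)dz'.
\]
The derivative of $1/\sT$ is positive on $[z_1,1]$ and equals $\beta$ at $1$.
Substitute $\cE(z-z')$ as the variable and use dominated convergence.
\end{proof}

Write $c=c_*$. Let $\bfe_3=\bfr_1+\bfr_2+\bfr_3$ be the decomposition of $\bfe_3$ into
eigenvectors of $a_*$. All three are nonzero, and $a_*^{-1}\bfr_j=-s_j\bfr_j$ with
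\[
s_1=\frac1{c-1},\qquad s_2=-1,\qquad s_3=-\frac1{c+1}.
\]
The acoustic vectors $\bfr_{1,3}$ have $dp=\Gamma/(2v_*)$ and $dT=\Gamma^2/(2\gamma)$,
so that $dT\,\bfr_2=\Gamma/\gamma$. The numbers $\alpha_j=b_*\bfr_j/(b_*\bfe_3)$, which
sum to $1$, are therefore
\begin{equation}\label{alphas}
\alpha_1=-\frac{\Gamma(c+1)}{2(c^2-\gamma)},\qquad
\alpha_2=\frac{c^2-1}{c^2-\gamma},\qquad
\alpha_3=\frac{\Gamma(c-1)}{2(c^2-\gamma)}.
\end{equation}
Here $c^2>\gamma$ because $v_*<P/2$. By \eqref{rayleigh},
\begin{equation}\label{pminus}
0<p_-/v_*=(2-\Gamma c^2/\gamma)/(\gamma+1).
\end{equation}
Thus $\Gamma<2$ and $\alpha_2>\alpha_3>0>\alpha_1$.

The function $\Xi(s)=\prod_j(s-s_j)^{-\alpha_j}$ is holomorphic off $[s_2,s_1]$, with
$\Xi\sim1/s$ at infinity. Write $[U]=\sum h_j\bfr_j$ and define, with a contour
around $[s_2,s_1]$,
\begin{equation}\label{H}
H(\lambda)=\frac1{2\pi i}\oint e^{\lambda s}\,\Xi(s)\sum_{j=1}^3
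\frac{\alpha_jh_j}{s-s_j}\,ds .
\end{equation}

\begin{proposition}\label{limit}
Locally uniformly on $\Re\lambda>0$,
\[
\cE^{-1}D(\lambda)\to-(\beta/q)\,w_1H(\lambda),\qquad
w_1:=\lambda e^{-\lambda\sigma}\ell(U_+^\sharp-U_*^\sharp)\ne0 .
\]
\end{proposition}

\begin{proof}
That $w_1\ne0$ follows from \eqref{jumps}. Let $\lambda$ range over a compact set.

{\it (i) (The region $x\ge1$)}
By \eqref{yw}, the functions $(y^\flat,w^\flat)=e^{\lambda\sigma x}(y,w)$ satisfy
\[
\begin{aligned}
w^\flat(x)&=-\lambda\int_x^\infty e^{\lambda(1+\sigma)(x-x')}\,r\,y^\flat\bfm\,dx',\\
y^\flat(x)&=\ell-\int_x^\infty\big(\lambda y^\flat(a^{-1}-a_+^{-1})+\cE w^\flat b\big)
e^{\lambda(a_+^{-1}+\sigma)(x-x')}\,dx'.
\end{aligned}
\]
Both exponentials are bounded, since $a_+^{-1}+\sigma$ is diagonalizable with
nonnegative eigenvalues. Hence $|w^\flat(x)|\le Cz^0(x)\sup_{x\ge1}|y^\flat|$, and
\[
\sup_{x\ge1}|y^\flat-\ell|\le C\cE\int_1^\infty z^0\,dx\;\sup_{x\ge1}|y^\flat| .
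\]
By Lemma \ref{square}, $y^\flat\to\ell$ uniformly, and
$\int_1^\infty(x-1)r\,dx=\int_1^\infty z^0\,dx\to0$. Therefore
\begin{equation}\label{data}
y(1)\to e^{-\lambda\sigma}\ell,\qquad
w(1)\to\lambda e^{-\lambda\sigma}\ell\big(U_+^\sharp-U^\sharp(1)\big).
\end{equation}

{\it (ii) (The region $0\le x\le1$)}
Put $\tilde y=(y-y(1))/\cE$. Then
\[
\begin{aligned}
\tilde y(x)&=-\int_x^1\big(\lambda(\tilde y+y(1)/\cE)a^{-1}+wb\big)\,dx',\\
w(x)&=w(1)+\lambda y(1)\big(U^\sharp(1)-U^\sharp(x)\big)
-\lambda\int_x^1\big(w+\cE r\,\tilde y\,\bfm\big)\,dx'.
\end{aligned}
\]
Let $n(x)=1+\sup_{[x,1]}|w|$. The first equation gives
$|\tilde y(x)|\le C(1-x)n(x)$. The second, with Lemma \ref{square}, gives
$n(x)\le C+C\int_x^1n$. So $n\le C$, and both integrals are uniformly Lipschitz in
$x$. By compactness, dominated convergence and \eqref{data}, every sequence has a
subsequence converging on $[0,1)$ to a solution of
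\begin{equation}\label{limitode}
\partial_t\tilde y=-\lambda\tilde ya_*^{-1}-wb_*,\qquad
t(\partial_t+\lambda)w=-\lambda\tilde y\,\bfm_*/\beta,\qquad t:=1-x,
\end{equation}
with $\tilde y=O(t)$ and $w\to w_1$ as $t\to0$. The same Gronwall argument shows that
this solution is unique.

{\it (iii) (The limiting solution)}
We claim that it is
\[
w=\frac{w_1}{2\pi i}\oint e^{\lambda ts}\,\Xi\,ds,\qquad
\tilde y\,\bfr_j=-\frac{\beta\alpha_j}{q\lambda}\,\frac{w_1}{2\pi i}
\oint\frac{e^{\lambda ts}\,\Xi}{s-s_j}\,ds .
\]
The conditions at $t=0$ follow from $\Xi\sim1/s$. The first equation in
\eqref{limitode} follows from $b_*\bfr_j=\beta\alpha_j/q$. The second follows by
integration by parts from $\bfm_*=q\sum(1+s_j)\bfr_j$ and
\[
-\big((s+1)\Xi\big)'=\sum_j\frac{\alpha_j(1+s_j)}{s-s_j}\,\Xi .
\]
Finally, by \eqref{yw}, $D/\cE$ tends to the value of $\lambda\tilde y[U]$ at $t=1$.
\end{proof}

\begin{corollary}\label{many}
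Under {\rm(H1)--(H2)}, $N(q,\cE)\to\infty$ as $\cE\to\infty$.
\end{corollary}

\begin{proof}
By Hurwitz's theorem, it suffices to show that $H$ has infinitely many zeros in
$\Re\lambda>0$. For $\pi/4\le\arg\lambda\le3\pi/4$, deform the contour in \eqref{H}
into three loops around the rays $s_j+i[0,\infty)$. Near $s_j$ the integrand is
$(s-s_j)^{-\alpha_j-1}$ times a holomorphic function. If the integrand is
holomorphic at $s_j$, the $j$th loop contributes nothing. Otherwise, by Watson's
lemma, it contributes
\[
C_j\lambda^{\rho_j}e^{s_j\lambda}\big(1+O(|\lambda|^{-1})\big),\qquad
C_j\ne0,\quad\rho_j\le\alpha_j .
\]
By \eqref{jumps}, $h_2\ne0$. So the second loop contributes, with $\rho_2=\alpha_2$.

At least one other loop contributes. Indeed, suppose that the integrand is
holomorphic at $s_3$. Since $\alpha_3>0$, we must have $h_3=0$. The sum in \eqref{H}
then vanishes at most to first order at $s_3$, so $\alpha_3=1$. By \eqref{jumps} and
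\eqref{pminus}, $h_3$ is a nonzero multiple of $(c-1)((3-\gamma)c-2\Gamma)$. Hence
$\gamma=(3c+2)/(c+2)$, and $\alpha_3=1$ becomes $(c+1)(c^2-2)=0$. Then
$\alpha_1=-3-2\sqrt2$ by \eqref{alphas}, and $s_1$ is a branch point.

Let $j$ run over the contributing indices in $\{1,3\}$. Put
\[
\varkappa=\min_j\frac{\alpha_2-\rho_j}{s_j-s_2}>0,\qquad
\lambda_n=in+\varkappa\log n .
\]
Along a subsequence, locally uniformly in $\zeta\in\C$,
\[
\frac{H(\lambda_n+\zeta)}{C_2\lambda_n^{\alpha_2}e^{s_2(\lambda_n+\zeta)}}
\to1+\sum_jC_j'e^{(s_j-s_2)\zeta},
\]
where $C_j'\ne0$ for a minimizing $j$. The limit is not a single exponential, so it
has a zero by Hadamard's factorization theorem. Thus $H$ has zeros at bounded
distance from infinitely many $\lambda_n$, and $\Re\lambda_n\to\infty$.
\end{proof}

\section{The viscous spectrum}

From now on $k_0$ is fixed and $\mu$ ranges over a compact interval $I$. All
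estimates and limits in this section are uniform in $\mu$. We write $\xi=x/\eps$.

\subsection{Profiles}

Introduce the total flux $g=F(W)-\eps B(W)W_x$, and put $Y=(u,e,z)$ and $X=(g,Y)$.
Since $v=g_1+u$, we have $W=\cW(X)$ for a smooth function $\cW$, and \eqref{rns}
becomes
\begin{equation}\label{first}
g_x=-\partial_t\cW(X)+R(\cW(X)),\qquad \eps Y_x=\cN(X),
\end{equation}
\[
\cN(X):=\Big(\frac v\nu(u+p-g_2),\ \frac v\kappa\big(e-\tfrac12u^2+ug_2-g_3\big),\
\frac{v^2}{d_0}(z-g_4)\Big).
\]
We have $\cN=0$ exactly when $g=F(W)$. At such points,
\[
\cN_Y=\diag\Big(\frac v\nu,\frac v\kappa,\frac{v^2}{d_0}\Big)
\begin{pmatrix}1-p/v&\Gamma/v&0\\ p&1&0\\0&0&1\end{pmatrix},
\]
and the second factor has determinant $1-c^2$. So $\cN_Y$ has three positive
eigenvalues at $W_-$, and two positive and one negative in the reaction zone.
Differentiating $\cN(F(W),Y)=0$ and $\cW(F(W),Y)=W$ gives
\begin{equation}\label{schur}
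\cW_g-\cW_Y\cN_Y^{-1}\cN_g=A^{-1}.
\end{equation}

By Gilbarg's theorem \cite{Gi}, the equation $Y_\xi=\cN(F(W_-),Y)$ has a connection
from $Y_-$ to $Y_*$, unique up to translation, along which $z=1$ and $v$ decreases.
This is the layer $\hat W$. We translate it so that $\hat Y(0)$ lies in a small,
open, backward invariant neighborhood of the source $Y_-$, on which
$T\le T_1-\theta$. Steady solutions of \eqref{first} with
$g=F(W_-)+(1-\zeta)\bfe_R$ satisfy
\begin{equation}\label{ode}
\zeta_\xi=-\eps\varphi(T)z,\qquad Y_\xi=\cN\big(F(W_-)+(1-\zeta)\bfe_R,\,Y\big).
\end{equation}
Let $\hat X$ and $X^0$ be the values of $X$ along $\hat W$ and $W^0$.

\begin{lemma}[cf.\ \cite{GS,Wi}]\label{profile}
For small $\eps$, \eqref{ode} has a solution $\bar X$, with $\bar W^\eps=\cW(\bar X)$,
which together with its derivatives depends continuously on $\mu$ in $L^\infty$ and
has the following properties.
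\begin{enumerate}
\item[\rm(i)] For $x\le0$: $\zeta=1$, $T\le T_1-\theta$ and
$|\bar X-X_-|\le Ce^{\theta\xi}$.
\item[\rm(ii)] For $x\ge0$: $|\bar X-X^0|\le C(e^{-\theta\xi}+\eps e^{-\theta x})$.
\item[\rm(iii)] As $\eps\to0$, $\bar X\to\hat X$ locally uniformly in $\xi$.
\item[\rm(iv)] The burnt state is a hyperbolic rest point of \eqref{ode}. The
variational equation along $\bar X$ has a solution that decays at $+\infty$ and has
$\zeta(0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eps=0$, the states of the reaction zone form a normally hyperbolic curve of
rest points of \eqref{ode}, parametrized by $\zeta$ near $[0,1]$. By Fenichel's
theorem \cite{Fe}, it persists as a locally invariant curve, $O(\eps)$-close in
$C^2$, which contains the burnt state. Its stable manifold is foliated by
one-dimensional fibers, which depend smoothly on the base point and the
parameters. Points of a fiber approach the orbit of the base point at rate
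$e^{-\theta\xi}$. The flow on the curve is $\zeta_x=-r(\zeta)+O(\eps\zeta)$. So the burnt
state is hyperbolic, and an orbit on the curve starting at $\zeta_0=1+O(\eps)$
differs from $X^0$ by $O(\eps e^{-\theta x})$.

For $\eps=0$, $\zeta$ is constant on fibers, and $(1,\hat Y(0))$ lies on the fiber
with base $\zeta_0=1$. Continue this point smoothly to a point of the fiber with
base $\zeta_0$ and parameter $\eps$. Its $\zeta$-coordinate is $\zeta_0+O(\eps)$ in $C^1$,
and so equals $1$ for a unique $\zeta_0=1+O(\eps)$. Let $\bar X$ be the orbit through
the resulting point. Backward in $\xi$ it stays below the ignition temperature and
tends to the source $Y_-$. This proves (i)--(iii). Differentiation with respect to
$\zeta_0$ gives the solution in (iv).
\end{proof}

\subsection{Resolvent estimate}

Let $L$ be the linearization of \eqref{rns} about $\bar W=\bar W^\eps$, and put
$\Lambda=\eps\lambda$. By \eqref{first}, the equation $LV=\lambda V$ is equivalent to
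\begin{equation}\label{eig}
X_\xi=\bA X,\qquad
\bA=\begin{pmatrix}J\cW_g&J\cW_Y\\ \cN_g&\cN_Y\end{pmatrix},\qquad
J=\eps\,dR-\Lambda,
\end{equation}
with coefficients evaluated at $\bar X$.

Let $\Omega=\{\Re\lambda\ge0\}\setminus\{0\}$. By the entropy identity, the nonreacting
equations linearized at a constant state have no Fourier mode with temporal
exponent in $\Omega$. So for $\eps=0$ and $\Lambda\in\Omega$, the matrix $\bA$ frozen at
$X_-$ or at $X^0(x)$ has no imaginary eigenvalue. The same is true of
$\bA(\pm\infty)$ for $\eps>0$, because $dR=0$ at $W_-$, while at $W_+$ the $z$-equation
decouples and is damped. Taking $\lambda=1$ and $\eps$ small, and using
\eqref{schur}, we see that each of $\bA(\pm\infty)$ has three eigenvalues of positive
real part.

We use the following standard consequences \cite{AGJ,MaZ,TZ2}. For
$\lambda\in\Omega$, the operator $\lambda-L:H^{1,2}\to L^2$ is Fredholm of index zero. Let
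$X_1,X_2,X_3$ be a basis of the solutions of \eqref{eig} decaying at $-\infty$, and
$Z_1,Z_2,Z_3$ a basis of the solutions of $Z_\xi=-Z\bA$ decaying at $+\infty$. Then the
eigenvalues of $L$ are the zeros of the Evans function
\[
D^\eps(\lambda)=\det(Z_iX_j).
\]
If the bases are analytic in $\lambda$, the order of a zero is the algebraic
multiplicity. By the first equation of \eqref{rns}, the preimage under $\lambda-L$ of
the dense subspace $\cH:=H^1\times(L^2)^3$ is $H^2$. So these statements also hold for
$\lambda-L:H^2\to\cH$.

\begin{lemma}\label{resolvent}
There is $C$ such that, for small $\eps$ and $\Lambda\in i\R$ with $|\Lambda|\ge C$,
\[
|V|_{H^{1,2}}\le C|(\Lambda-\eps L)V|_\cH\qquad\text{for all }V\in H^2,
\]
the norms being taken in the variable $\xi$.
\end{lemma}

\begin{proof}
Let $(f_1,f_2)=(\Lambda-\eps L)V$, and let a prime denote $\partial_\xi$. The
coefficients and their derivatives are bounded uniformly in $\eps$. The last three
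equations read $\Lambda V_2-(B_2V_2')'=f_2+O(|V|+|V'|)$. The matrix $B_2$ is triangular
with positive diagonal, and so is positive definite after a constant rescaling of
the components. Pairing with $V_2$, taking real and imaginary parts, and then using
the equation, we obtain for large $|\Lambda|$
\begin{equation}\label{parabolic}
|\Lambda|^{1/2}|V_2|_{H^1}+|V_2|_{H^2}\le C(|f_2|_{L^2}+|v|_{H^1}).
\end{equation}
Along the profile, $\bar p-\nu\bar u'/\bar v=P-\bar v$. So the momentum equation gives
\[
\nu u''=\Lambda\bar vu-(P-\bar v)v'+O(|V|+|V_2'|+|f_2|).
\]
Combining this with the derivative of $\Lambda v+v'-u'=f_1$, we find that the variable
$h=v'-\bar vu/\nu$ of Kanel' \cite{Ka} satisfies
\[
\Lambda h+h'+\nu^{-1}(P-\bar v)h=O(|V|+|V_2'|+|f_1'|+|f_2|).
\]
By Lemma \ref{profile}, $P-\bar v\ge p_-/2$ for small $\eps$. Pairing with $h$ yields
$|v'|_{L^2}\le C(|v|_{L^2}+|V_2|_{H^1}+|f|_\cH)$. Also
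$|\Lambda||v|_{L^2}\le|v'|_{L^2}+|u'|_{L^2}+|f_1|_{L^2}$. For large $|\Lambda|$, these two
bounds and \eqref{parabolic} give the result.
\end{proof}

\subsection{Reduced equations}\label{s:reduced}

Suppose that $\lambda\in\Omega$ and that $\eta:=\eps(1+|\lambda|)$ is small, so that
$J=O(\eta)$. We recall three facts from \cite{Co}. A bounded, uniformly hyperbolic,
slowly varying system has an exponential dichotomy. Dichotomies persist under
uniformly small perturbations. They extend across bounded intervals. Hence, by
Lemma \ref{profile}, the equation $Y_\xi=\cN_Y(\bar X)Y$ has a dichotomy on $\xi\ge0$
with one stable direction, uniformly in $\eps$. On $\xi\le0$ all its solutions decay
backward at a uniform rate. We take $\theta$ smaller than these rates.

Write adjoint solutions as $(Z^g,Z^Y)$. The graph $Z^Y=Z^gK$ is invariant if
\begin{equation}\label{riccati}
K_\xi=-K\cN_Y-J\cW_Y+J\cW_gK+K\cN_gK .
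\end{equation}
The dichotomy and the contraction principle give a solution $K=O(\eta)$ on $\xi\ge0$,
analytic in $\lambda$. On this graph,
\[
Z^g_x=-Z^gG^\eps,\qquad \eps G^\eps:=J\cW_g+K\cN_g .
\]

Freeze the coefficients of \eqref{riccati} at the point of $X^0$ with mass fraction
$z$. By the implicit function theorem, the right side has a unique small zero
\[
K^0(z,\Lambda,\eps)=-J\cW_Y\cN_Y^{-1}+O(\eta^2),
\]
which is smooth in its arguments and analytic in $\Lambda$. The difference
$K-K^0(z^0(x),\Lambda,\eps)$ is $O(\eta)$. It solves an $O(\eta)$ perturbation of the linear
equation $K_\xi=-K\cN_Y$, with a source that is
$O(\eta)(e^{-\theta\xi}+\eps e^{-\theta x})$ by Lemma \ref{profile}(ii). By the dichotomy,
it obeys the same bound as the source. Consequently
\begin{equation}\label{Geps}
G^\eps=-\lambda\cM(z^0,\Lambda)+G_1(z^0,\Lambda,\eps)+\Theta,\qquad
|\Theta|\le C\eta\big(\eps^{-1}e^{-\theta x/\eps}+e^{-\theta x}\big).
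\end{equation}
Here the smooth functions $\cM$ and $G_1$ are defined by
$-\Lambda\cM+\eps G_1=J\cW_g+K^0\cN_g$. By \eqref{schur}, $\cM(z,0)=A^{-1}$ and
$G_1(z,0,0)=\cC A^{-1}$. Note that $\int_0^\infty e^{\theta x/2}|\Theta|\,dx=O(\eta)$.

\begin{lemma}\label{slow}
There is an adjoint solution $Z_1=(Z^g,Z^gK)$, decaying at $+\infty$, such that:
\begin{enumerate}
\item[\rm(a)] on compact subsets of $\Omega$ it is analytic in $\lambda$, and
$Z^g(0)\to Z(0)$ uniformly as $\eps\to0$;
\item[\rm(b)] if $|\lambda|\to\infty$ and $\eta\to0$, then after normalization
$Z^g(0)\to(\ell_1(U_*),0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $G^\eps_+:=G^\eps(+\infty)\to G_+$. So $G_+^\eps$ has a simple eigenvalue
$\rho_+\to\lambda\sigma$, with an analytic left eigenvector tending to $Z_+$. By
\eqref{Geps}, $G^\eps-G^\eps_+\to G-G_+$ in $L^1(e^{\theta x/2}dx)$. Thus the solution of
the analogue of \eqref{volterra} for $G^\eps$ converges to $Z^\flat$.

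(b) For $\eps=0$ the frozen system splits into a gas part and a $(g_4,z)$ part. So
$K^0$ and $\cM$ are block diagonal. The numbers $-\Lambda m_j$ are eigenvalues of the
frozen matrix $\bA$, and so are never imaginary for $\Lambda\in\Omega$. Their real parts
therefore have the signs that they have for small real $\Lambda>0$. Thus Lemma
\ref{tracking} applies to \eqref{Geps}.

In both cases $Z^g=O(|e^{-\rho_+x}|)$. Now $\eps\rho_+$ is an eigenvalue of
$\bA(+\infty)$, so it is never imaginary. It is continuous as $\lambda$ is rotated to the
positive real axis, where it has positive real part. Hence $\Re\rho_+>0$.
\end{proof}

\subsection{Convergence of the spectrum}

\begin{proposition}[cf.\ \cite{Z2}]\label{viscous}
{\rm(a)} For suitable analytic bases, $D^\eps/\eps\to-D$ as $\eps\to0$, uniformly for
$\mu\in I$ and $\lambda$ in compact subsets of $\Omega$.

{\rm(b)} Under {\rm(D1)}, there is $\omega_*$ such that, for all small $\eps$ and all
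$\mu\in I$, $L$ has no eigenvalue $i\omega$ with $|\omega|\ge\omega_*$.
\end{proposition}

\begin{proof}
{\it (i) (Choice of bases)}
Let $\eta\to0$ in either case of Lemma \ref{slow}. Then $\bA$ is an $O(\eta)$
perturbation of the triangular system with $J=0$. We apply persistence of
dichotomies after a shift by $\theta$. The solutions of \eqref{eig} that decay at
$-\infty$ are parametrized by $Y(0)$ and satisfy $|X|\le Ce^{\theta\xi}|Y(0)|$. There is a
two-dimensional space of adjoint solutions with $|Z|\le Ce^{-\theta\xi}|Z(0)|$ on
$\xi\ge0$. Both spaces are analytic in $\lambda$.

Limits of these solutions solve the equations with $J=0$ and coefficients at
$\hat X$. A decaying adjoint solution of that system is determined by $Z^Y(0)$, and
satisfies $Z^Y\hat Y_\xi\equiv0$. Complete $\hat Y_\xi(0)$ to a basis by vectors
$y_2,y_3$, and put $y_1=\bar Y_\xi(0)$. Define $X_j$ by $Y_j(0)=y_j$. Choose $Z_2,Z_3$ in
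the two-dimensional space so that $Z_i^Y(0)y_j=\delta_{ij}$ for $i,j=2,3$, and take
$Z_1$ from Lemma \ref{slow}.

The $g$-component of $X_j(0)$ is $-\Lambda\int_{-\infty}^0d\cW\,X_j\,d\xi=O(\eta)$. Hence
$Z_iX_j\to\delta_{ij}$ for $i=2,3$ and $j=1,2,3$, while $Z_1X_j=O(\eta)$. It follows that
$D^\eps=Z_1X_1+o(\eta)$.

{\it (ii) (The main entry)}
The function $\bar X_\xi=(\eps R(\bar W),\bar Y_\xi)$ solves \eqref{eig} with $\Lambda=0$.
Therefore $(Z_1\bar X_\xi)_\xi=\Lambda Z^g\bar W_\xi$. Integrate over a fixed interval
$[0,\xi_1]$. There $Z^g=Z^g(0)+o(1)$, and $\bar Y_\xi(\xi_1)=O(e^{-\theta\xi_1}+\eps)$. We get
\[
(Z_1\bar X_\xi)(0)=Z^g(0)\Big(\eps R(\hat W(\xi_1))
-\Lambda\big(\hat W(\xi_1)-\hat W(0)\big)\Big)+O(\eta e^{-\theta\xi_1})+o(\eta).
\]
Next, $X_1\to\hat X_\xi$ on $\xi\le0$, with a uniform exponential bound, and
$R(\bar W(0))=0$. So
\[
X_1(0)-\bar X_\xi(0)=\big(-\Lambda(\hat W(0)-W_-)+o(\eta),\ 0\big).
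\]
Adding the two contributions and letting $\xi_1\to\infty$, we obtain
\begin{equation}\label{expansion}
D^\eps=-Z^g(0)\big(\Lambda[W]-\eps R(W_*)\big)+o(\eta).
\end{equation}
With Lemma \ref{slow}(a), this proves (a).

{\it (iii) (High frequencies)}
If (b) fails, there are $\eps_n\to0$, $\mu_n\in I$ and imaginary eigenvalues $\lambda_n$
with $|\lambda_n|\to\infty$. By Lemma \ref{resolvent}, we may assume that
$\Lambda_n\to\Lambda_\infty\in i\R$.

If $\Lambda_\infty=0$, then \eqref{expansion} and Lemma \ref{slow}(b) give
$D^{\eps_n}/\Lambda_n\to-\ell_1(U_*)[U]\ne0$, a contradiction.

If $\Lambda_\infty\ne0$, the matrices $\bA$ frozen at $X_-$ and along $X^0$ are uniformly
hyperbolic. So \eqref{eig} has dichotomies on both half-lines, uniformly in $n$. The
eigenfunctions, normalized by $|X(0)|=1$, are bounded by $Ce^{-\theta|\xi|}$. A
subsequence converges to an eigenfunction of the nonreacting equations linearized
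about $\hat W$. Its $z$-component satisfies
$\Lambda_\infty z+z'=(d_0z'/\hat v^2)'$, and so vanishes, as one sees by pairing with
$z$. The remaining components contradict (D1).
\end{proof}

\section{Construction of galloping solutions}

We now fix $\eps$. Let $I=[\mu_1,\mu_2]$, $0<\omega_1<\omega_2$ and $\rho>0$, and set
\[
\cB=I\times[\omega_1,\omega_2],\qquad
\cR_k=\{0\le\Re\lambda\le\rho,\ k\omega_1\le\Im\lambda\le k\omega_2\}.
\]

\begin{proposition}\label{hopf}
Suppose that, for some integer $k_1\ge1$:
\begin{enumerate}
\item[\rm(i)] for $k>k_1$ and $(\mu,\omega)\in\cB$, $ik\omega$ is not an eigenvalue of $L_\mu$;
\item[\rm(ii)] for $1\le k\le k_1$, $L_\mu$ has no eigenvalue on the top, bottom or right
edge of $\cR_k$ when $\mu\in I$, and none on the left edge when $\mu=\mu_1,\mu_2$;
\item[\rm(iii)] the change $\iota_k$, from $\mu_1$ to $\mu_2$, in the number of eigenvalues
in $\cR_k$ satisfies $\iota_1\ne0$ and $\iota_2=\dots=\iota_{k_1}=0$.
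\end{enumerate}
Then for every small $\amp>0$ there is a solution as in Definition \ref{gallop}, with
$(\mu,\omega)\in\cB$.
\end{proposition}

With $\tau=\omega t$, the equation to be solved is
\begin{equation}\label{pert}
\omega V_\tau-L_\mu V=\partial_xn_1(V)+n_2(V)\bfe_R .
\end{equation}
The first component of $n_1$ vanishes, since the first equation of \eqref{rns} is
linear. The others are affine in $\partial_xV_2$ and are
$O(|V|^2+|V||\partial_xV_2|)$. The scalar $n_2$ is $O(|V|^2)$. For small $V$ it vanishes
on $x\le0$, by Lemma \ref{profile}(i). Since $H^1(\R)$ is an algebra, $n=(n_1,n_2)$ is a
smooth map from a ball of $H^{1,2}$ to $\cH_1:=H^1(\R)^3\times L^2(0,\infty)$. Its
derivatives are bounded and continuous in $\mu$, and $n(0)=0$, $dn(0)=0$. By the chain
rule in $\tau$,
\begin{equation}\label{lip}
|n(V)-n(\tilde V)|_{H^1(\TT;\cH_1)}\le C(|V|_\cX+|\tilde V|_\cX)\,|V-\tilde V|_\cX .
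\end{equation}

\subsection{The mean mode}

Zero lies in the essential spectrum of $L$. The form of the right side of
\eqref{pert} nevertheless allows us to solve for the time average.

\begin{lemma}\label{mean}
There is a bounded linear map $\cS_0:\cH_1\to H^{1,2}$, continuous in $\mu$, such that
$V=\cS_0(n_1,n_2)$ solves $-LV=\partial_xn_1+n_2\bfe_R$.
\end{lemma}

\begin{proof}
We seek the linearized total flux in the form $g=n_1-\zeta\bfe_R$. The equation becomes
\[
\zeta_x+d(\varphi z)\,Y=-n_2,\qquad
\eps Y_x-\cN_YY+\zeta\,\cN_g\bfe_R=\cN_gn_1 .
\]
The left side is the variational operator of \eqref{ode}. As $d(\varphi z)=0$ for
$x\le0$, it defines a bounded map
\[
\cT:H^1_0(0,\infty)\times H^1(\R)^3\to L^2(0,\infty)\times L^2(\R)^3,
\]
where $\zeta$ is extended by zero.

This map is onto. Indeed, on $x\ge0$ there is an $H^1$ solution for any $L^2$ source,
because the burnt state is hyperbolic. By Lemma \ref{profile}(iv) we may arrange that
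$\zeta(0)=0$. On $x\le0$ we put $\zeta=0$ and solve backward for $Y$. The result is in $H^1$,
since $\cN_Y(X_-)$ has positive eigenvalues.

Thus $\cT^*(\cT\cT^*)^{-1}$ is a right inverse, continuous in $\mu$. Since $\zeta$ and $n_1$
are in $H^1$, the second equation gives $Y\in H^2$. Finally $g_1=0$, so $v=u$ and
$V\in H^2$.
\end{proof}

\subsection{Fixed-point scheme}

For $k>k_1$, put $\cS_k=(ik\omega-L_\mu)^{-1}$. By hypothesis (i) and Lemma
\ref{resolvent}, these maps from $\cH$ to $H^{1,2}$ are bounded uniformly in $k$ and
$(\mu,\omega)\in\cB$. Each of them is continuous on $\cB$.

For $1\le k\le k_1$, the operators $\lambda-L_\mu:H^2\to\cH$ form a continuous Fredholm
family of index zero over the compact set $I\times\cR_k$. Choose a finite-dimensional
space $\cF_k\subset\cH$ which, together with any one of their ranges, spans $\cH$. Let
$\Pi_k$ be the orthogonal projection onto $\cF_k^\perp$. Then $\Pi_k(\lambda-L_\mu)$ maps
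onto $\cF_k^\perp$, and so has a continuous right inverse. Let $\cS_k:\cH\to H^2$ be
$\Pi_k$ followed by this right inverse at $\lambda=ik\omega$. The kernels of
$\Pi_k(\lambda-L_\mu)$ form a vector bundle of rank $\dim\cF_k$ over a contractible base.
Choose continuous isomorphisms $E_k(\mu,\lambda)$ from $\cF_k$ onto the kernels, and put
\[
A_k=(\lambda-L_\mu)E_k:\cF_k\to\cF_k .
\]

The zeros of $\det A_k$ are the eigenvalues of $L_\mu$. Their local degrees in $\lambda$ are
the algebraic multiplicities, since locally $E_k$ differs from a holomorphic frame by a
continuous invertible factor. By (ii), the zeros on the boundary of the box
$I\times\cR_k$ lie in the interiors of the three faces $\mu=\mu_1$, $\mu=\mu_2$ and
$\Re\lambda=0$. The winding numbers around these faces, oriented as parts of the
boundary, sum to zero. Hence
\begin{equation}\label{winding}
\det A_k(\mu,ik\omega)\ \text{ has winding number }\pm\iota_k\text{ along }\partial\cB .
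\end{equation}

Let $\cS$ act on $n\in H^1(\TT;\cH_1)$ as follows. It applies $\cS_0$ to the mean of $n$. For
$k\ge1$ it applies $\cS_k$ to the $k$th Fourier coefficient of
$\partial_xn_1+n_2\bfe_R$, which lies in $\{0\}\times(L^2)^3\subset\cH$. Negative modes are
defined by conjugation. By Parseval's identity, $\cS$ is uniformly bounded into $\cX$. By
dominated convergence, it is strongly continuous in $(\mu,\omega)$. We shall not need
differentiability in $\omega$, which would cost a derivative.

For $\psi=(\psi_k)\in\cF:=\bigoplus_{k=1}^{k_1}\cF_k$, consider
\begin{equation}\label{fixed}
V=V_\psi+\cS n(V),\qquad
V_\psi:=2\Re\sum_{k=1}^{k_1}e^{ik\tau}E_k(\mu,ik\omega)\psi_k .
\end{equation}
By \eqref{lip}, for small $\psi$ this is a uniform contraction on a small ball of $\cX$. Its
fixed point $V=V_\psi+O(|\psi|^2)$ is continuous in $(\mu,\omega,\psi)$. By uniqueness, the
rotation $\psi_k\mapsto e^{ik\vartheta}\psi_k$ shifts $\tau$ by $\vartheta$.

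The fixed point satisfies the Fourier components $k=0$ and $|k|>k_1$ of \eqref{pert}. For
$1\le k\le k_1$, the difference of the two sides is annihilated by $\Pi_k$. It is therefore
an element
\begin{equation}\label{reduced}
\Phi_k(\mu,\omega,\psi)=A_k(\mu,ik\omega)\psi_k+O(|\psi|^2)
\end{equation}
of $\cF_k$. The map $\Phi=(\Phi_k)$ is continuous and commutes with the rotations, and $V$
solves \eqref{pert} whenever $\Phi=0$.

\subsection{Solution of the reduced equation}

\begin{proof}[Proof of Proposition \ref{hopf}]
We show that $\Phi$ has a zero with $|\psi|=\amp$, for every small $\amp$. The argument is a
version of the obstruction used in \cite{Iz,CMY}. Identify $\cB$ with the unit disk
$\{|\zeta|\le1\}\subset\C$. Choose orthonormal coordinates $\psi^1,\dots,\psi^n$ on $\cF$ in which
the rotations act with weights $l_1,\dots,l_n$. Since $\iota_1\ne0$, we have $\cF_1\ne0$, and we
may take $l_1=1$.

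On $\partial\cB$ the matrices $A_k$ are invertible. So, on $\partial\cB\times\{|\psi|=\amp\}$, the
straight-line homotopy from $\Phi$ to its linear part has no zeros. A loop of invertible
complex matrices is determined up to homotopy by the winding number of its determinant. By
\eqref{winding} and (iii), the boundary values of $\Phi$ are thus homotopic, through
equivariant maps without zeros, to those of
\[
\Phi^0=(\zeta^\iota\psi^1,\psi^2,\dots,\psi^n),\qquad\iota=|\iota_1|>0,
\]
after reversing the orientation of the disk if necessary.

Let $m$ be a common multiple of the $l_j$. Given any equivariant map with components
$\Phi^j$, put
\[
\tilde\Phi^j(\zeta,y)=\Phi^j\big(\zeta,y_1^{l_1},\dots,y_n^{l_n}\big)^{m/l_j}
\qquad\text{on }\ \sum_j|y_j|^{2l_j}=\amp^2 .
\]
This set of $y\in\C^n$ is a sphere on which $y\mapsto e^{i\vartheta}y$ acts freely, with quotient
$\C P^{n-1}$, and $\tilde\Phi(\zeta,e^{i\vartheta}y)=e^{im\vartheta}\tilde\Phi(\zeta,y)$. So
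$\tilde\Phi$ is a section of a fixed complex vector bundle of rank $n$ over the oriented
$2n$-manifold $\cB\times\C P^{n-1}$. For a section without zeros on the boundary, the
relative Euler number, that is, the algebraic count of zeros, depends only on the homotopy
class of the boundary values. It is therefore the same for $\tilde\Phi$ and for
\[
\tilde\Phi^0=(\zeta^{\iota m}y_1^m,\ y_2^m,\dots,y_n^m).
\]
The latter section vanishes only at $\zeta=0$, $y=[1:0:\dots:0]$, where its local degree is
$\iota m^n\ne0$. Hence $\Phi$ has a zero with $|\psi|=\amp$.

The corresponding fixed point of \eqref{fixed} solves \eqref{pert}. The bounds in
Definition \ref{gallop} follow from $V=V_\psi+O(\amp^2)$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:transition}]
Take $\cQ$ from Proposition \ref{isolation}. By that proposition, Corollary \ref{basic} and
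Rouch\'e's theorem, $N$ is finite, and is locally constant off a locally finite set.

Let $N(\mu_0+)\ne N(\mu_0-)$. For $\mu\ne\mu_0$ near $\mu_0$, $D$ has no zero in
$i\R\setminus\{0\}$. So each of the finitely many zeros $i\omega$, $\omega>0$, at $\mu_0$ has a
crossing number: the change, as $\mu$ passes $\mu_0$, in the number of nearby zeros with
$\Re\lambda>0$. No zero can enter through the origin or from infinity. Hence twice the sum of
the crossing numbers is $N(\mu_0+)-N(\mu_0-)$. Let $\omega_0$ be the \emph{largest} frequency
whose crossing number is nonzero.

Take $\omega_*$ from Proposition \ref{viscous}(b), for a compact neighborhood of $\mu_0$, and
choose $k_1\ge2\omega_*/\omega_0$. Given $\delta$, put $\omega_{1,2}=\omega_0\mp\rho$. Here
$\rho<\min\{\delta,\omega_0/2\}$ is so small that, for $k\le k_1$, $\cR_k$ contains no zero of $D$ at
$\mu_0$ except possibly $ik\omega_0$. Then choose a sufficiently short interval
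$I\subset(\mu_0-\delta,\mu_0+\delta)$ centered at $\mu_0$. The zeros of $D$ now satisfy conditions
(ii) and (iii) of Proposition \ref{hopf}; the equalities in (iii) hold because $\omega_0$ is
maximal.

By Proposition \ref{viscous}(a) and Rouch\'e's theorem, the eigenvalues of $L_\mu$ satisfy (ii)
and (iii) for all small $\eps$. By Proposition \ref{viscous}(b), they satisfy (i). Proposition
\ref{hopf} shows that $\mu_0$ is a galloping point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:existence}]
For large $\cE$, Corollary \ref{many} and Rouch\'e's theorem give $N>0$ for $q$ near $q_1$. By
Corollary \ref{basic}, $N=0$ for $q$ near $0$. So $N$ has a jump in $(0,q_1)$, and Theorem
\ref{t:transition} gives (a).

On a line $q=q_1\notin\cQ$, $N$ is finite, is locally constant off a locally finite set, and tends
to infinity. So it has jumps at a sequence $\cE_j\to\infty$, which gives (b).

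In cases (i) and (ii) we have $\gamma(3-\gamma)M^2>3\gamma-1$, so admissible $q_1$ exist. Condition
(D1) is verified in Appendix \ref{examples}.
\end{proof}

\appendix
\section{Gases satisfying (D1)}\label{examples}

1. (Strong shocks) Humpherys \cite[Corollary 1.2]{Hu} proves the following. Let
$(\Gamma,\kappa/\nu)$ lie in a certain explicit region, which contains the strip $0<\Gamma<2$,
$2/3<\kappa/\nu\le9/5$. Then, for sufficiently large $M$, the integrated Evans function of the
ideal-gas layer $\hat W$ has no zero in $\Re\Lambda\ge0$. The integrated and unintegrated problems
have the same nonzero eigenvalues, so (D1) holds. This is case (i).

\medskip
2. (Adiabatic index near one) Fix $v_-$, $M>1$, $\nu$ and $\kappa$. Multiply the energy equation by
$\Gamma$, so that the third conserved quantity is $T+\Gamma u^2/2$. The nonreacting system is then
smooth up to $\Gamma=0$, where the third equation is $T_t+T_\xi=(\kappa T_\xi/v)_\xi$. The
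characteristic speeds at the endstates remain simple and nonzero. The linearization at a
constant state is triangular at $\Gamma=0$, and still has no Fourier mode with exponent in
$\Omega$. At $\Gamma=0$ the layer is
\[
\hat T=T_-,\qquad\hat u=\hat v,\qquad\nu\hat v'=T_--\hat v(P-\hat v)<0 .
\]
It joins a source to a saddle, and so varies continuously with $\Gamma$, with uniform exponential
decay.

This limiting layer has no eigenvalue $\Lambda\in\Omega$. Indeed, the temperature component of an
eigenfunction satisfies $\Lambda T+T'=(\kappa T'/\hat v)'$, and so vanishes. The other two
components have mean zero. Their antiderivatives, again called $v$ and $u$, satisfy
\[
\Lambda v+v'-u'=0,\qquad\hat v(\Lambda u+u')-(P-\hat v)v'=\nu u'' .
\]
Following Matsumura and Nishihara \cite{MN}, pair these equations with $v$ and $u/(P-\hat v)$. By
the profile equation,
\[
\Re\Lambda\int\Big(|v|^2+\frac{\hat v|u|^2}{P-\hat v}\Big)+\int\frac{\nu|u'|^2}{P-\hat v}
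-\frac12\int\Big(\frac{T_-}{(P-\hat v)^2}\Big)'|u|^2=0 .
\]
All three terms are nonnegative, so $u=0$, and then $v=0$.

Now suppose that there are eigenvalues $\Lambda_n\in i\R\setminus\{0\}$ with $\Gamma_n\to0$. We argue
as in step (iii) of the proof of Proposition \ref{viscous}, with $R=0$ and with the constant state
$W_*$ in place of the reaction zone. The proof of Lemma \ref{resolvent} is uniform in $\Gamma$ in the
present variables, so $\Lambda_n$ is bounded. A nonzero limit point would be an eigenvalue for
$\Gamma=0$, which we have excluded. If $\Lambda_n\to0$, the derivation of \eqref{expansion} applies
with $\eta=|\Lambda|$. The reduced adjoint equation now has constant coefficients up to
$O(|\Lambda|e^{-\theta\xi})$, so $Z^g(0)=\ell_1(U_*)+O(|\Lambda|)$. We recover, uniformly in $\Gamma$, the
low-frequency expansion of \cite{GZ}: the Evans function is
$-\Lambda(\ell_1(U_*)[U]+o(1))$. By \eqref{jumps}, $\ell_1(U_*)[U]$ has a nonzero limit as
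$\Gamma\to0$. This contradiction proves (D1) in case (ii).

\end{document}
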